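\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,url,amssymb,enumerate,colonequals,mathrsfs}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\EE}{{\mathscr E}}
\newcommand{\Qdist}{{\mathscr Q}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\HH}{{\operatorname{H}}}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Mat}{Mat}
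\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Seq}{Seq}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Selmer groups of elliptic curves ordered by a modified height]{The distribution of $2^\infty$-Selmer groups of elliptic curves\\ ordered by a modified height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bhargava, Kane, Lenstra, Poonen, and Rains constructed a probability distribution from random maximal isotropic $\Z_p$-modules, and conjectured that it governs the $p^\infty$-Selmer groups of elliptic curves ordered by naive height. For $p=2$, we prove that it is the distribution of the Selmer group over all elliptic curves over any given number field, for several heights that differ from the naive one in the weight given to quadratic twisting. Over $\Q$, one of these heights has logarithm $h+O(h^\epsilon)$, where $h$ is the logarithmic naive height. In each of these orderings, 100\% of elliptic curves have rank at most~$1$. The proof shows that for almost every curve, the conjectured distribution already appears among twists that are much smaller than any power of its height. The naive height itself is not covered.
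\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Selmer sequence}

Let $k$ be a number field, and let $\EE$ be the set of isomorphism classes of elliptic curves over $k$. Descent attaches to each $E \in \EE$ an exact sequence
\begin{equation}
\tag{$\Seq_E$}
 0 \to E(k) \otimes \Q_2/\Z_2 \to \Sel_{2^\infty} E \to \Sha[2^\infty] \to 0 .
\end{equation}
Let $\Seq'_E$ be the short exact sequence with the same middle term whose first term is the maximal divisible subgroup of $\Sel_{2^\infty} E$. Its isomorphism class is determined by that of the middle term, and it equals $\Seq_E$ if and only if $\Sha[2^\infty]$ is finite.

Bhargava, Kane, Lenstra, Poonen, and Rains built a short exact sequence from two random maximal isotropic summands of $\Z_p^{2n}$, and proved that it has a limiting distribution $\Qdist$ as $n \to \infty$ \cite[Theorem~1.2]{BKLPR}. We always take $p=2$. By \cite[Theorem~1.10 and \S3.8]{BKLPR}, the distribution $\Qdist$ is supported on the split sequences with outer terms $(\Q_2/\Z_2)^\rho$ and $G$, where $\rho \in \{0,1\}$ and $G$ is a finite abelian $2$-group admitting a nondegenerate alternating pairing. Such a sequence has probability
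\[
 \frac12 \cdot \frac{(\#G)^{1-\rho}}{\#\Sp(G)} \prod_{i > \rho} (1-2^{1-2i}).
\]

\begin{question}
Is $\Qdist$ also the limit when the random modules are replaced by the set of all elliptic curves of bounded height?
\end{question}

Conjecture~1.3 of \cite{BKLPR} predicts a positive answer for $\Seq_E$ and the naive height. We obtain a positive answer for $\Seq'_E$ and for some nearby heights, which we now define.

\subsection{Heights}
\label{S:heights}

The \defi{naive height} $H(E)$ is the least value of
\[
 \max_{\iota \colon k \to {\mathbb C}} \max\bigl(|\iota A|^3,|\iota B|^2\bigr)^{[k:\Q]}
\]
over the models $y^2=x^3+Ax+B$ of $E$ with $A,B \in \calO_k$. The other usual definitions agree with this one up to a bounded factor. Write $|\fa|$ for the norm of an ideal $\fa$. For $d \in k^\times/k^{\times 2}$, let $\fd$ be the product of the primes at which $d$ has odd valuation, let $|d| \colonequals |\fd|$, and let $E^d$ be the quadratic twist of $E$ by $d$.

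Choose a curve of least height in each quadratic twist class, and call the resulting set $\EE^0$. Every $E \in \EE$ has the form $E_0^d$ with $E_0 \in \EE^0$, and $E$ determines $E_0$ and $|d|$. If $k=\Q$, then
\[
 H(E)=H(E_0)\,|d|^6 .
\]
Fix $c>0$. Fix also a nondecreasing concave function $\phi \colon [0,\infty) \to [0,\infty)$ such that $\phi(h)$ grows faster than every power of $\log h$; an example is $h^\epsilon$ with $0<\epsilon<1$. Define
\begin{align*}
 H_1(E) &\colonequals H(E_0) \max\bigl(1,\; |d| \exp(-\phi(\log H(E_0))) \bigr)^6, \\
 H_2(E) &\colonequals H(E_0)\, |d|^{6/5}, \\
 H_3(E) &\colonequals \max\bigl(H(E_0),\, |d|^c\bigr).
\end{align*}
If $k=\Q$ and $h=\log H(E)$, then $h-6\phi(h) \le \log H_1(E) \le h$. The height $H_3$ orders the equations $dy^2=x^3+Ax+B$ by the size of their three coefficients, with an arbitrary weight on $d$.

\begin{theorem}
\label{T:main}
Let $k$ be a number field, and order $\EE$ by $H_1$, $H_2$, or $H_3$. Then for every short exact sequence ${\mathscr S}$ of $\Z_2$-modules, the set of $E \in \EE$ with $\Seq'_E \simeq {\mathscr S}$ has density $\Qdist({\mathscr S})$.
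\end{theorem}

The proof is completed in Section~\ref{S:conclusion}. In each of the three orderings, Theorem~\ref{T:main} gives the following.
\begin{itemize}
\item The $\Z_2$-corank of $\Sel_{2^\infty} E$ is $0$ for 50\% of all elliptic curves over $k$, and $1$ for 50\%. Hence 100\% have rank at most $1$, and at least 50\% have rank $0$.
\item The group $\Sel_2 E$ has the distribution conjectured by Poonen and Rains \cite{PR}, and each $\Sel_{2^e} E$ has the distribution conjectured in \cite[\S5.5]{BKLPR}.
\item Among the curves of corank $0$, the group $\Sha[2^\infty]$ has the distribution conjectured by Delaunay \cite{Del}.
\end{itemize}

\begin{remark}
The preprint \cite{OAI} shows that an elliptic curve over $\Q$ with $2^\infty$-Selmer corank $\rho \le 1$ has rank $\rho$ and finite $\Sha$. With that result, $\Seq'_E$ may be replaced by $\Seq_E$ in Theorem~\ref{T:main} when $k=\Q$, so that half of the curves have rank $0$ and half have rank $1$. We do not use \cite{OAI} anywhere else.
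\end{remark}

\begin{remark}
We do not prove \cite[Conjecture~1.3]{BKLPR} in its original form. Our argument needs $|d|$ to be large for most curves, whereas for the naive height $|d|$ is bounded in probability. It also says nothing about the distribution of $\Sha[p^\infty]$ for odd $p$.
\end{remark}

\begin{remark}
Among the heights $H(E_0)|d|^a$, the height $H_2$ is the only one for which both $H(E_0)$ and $|d|$ tend to infinity in probability. For $a<6/5$, every twist class has positive density, and over $\Q$ the conclusion of Theorem~\ref{T:main} is then false: some twist classes have $2$-Selmer rank exceeding any given bound at least half of the time \cite{KLO}.
\end{remark}

\subsection{Small twists of a typical curve}

Let $\Qdist_{E,Y}$ be the distribution of $\Seq'_{E^d}$ when $d$ is chosen uniformly among the classes with $|d| \le Y$. We will deduce Theorem~\ref{T:main} from the following statement.

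\begin{theorem}
\label{T:twists}
Let $\eta>0$. For 100\% of $E \in \EE$, ordered by naive height, the total variation distance from $\Qdist_{E,Y}$ to $\Qdist$ is at most $\eta$ for every $Y \ge \exp(\phi(\log H(E)))$.
\end{theorem}

For a fixed curve and $Y \to \infty$, the distribution of $\Sel_2 E^d$ was found in the case of full $2$-torsion by Heath-Brown \cite{HB} and Kane \cite{Kan}. Smith \cite{SmiI,SmiII} found the distribution of $\Sel_{2^\infty} E^d$ for a large class of curves, including those over $\Q$ without rational $2$-torsion. The constants in these theorems depend on $E$, so they do not apply when $H(E)$ is as large as a power of $Y$. In Theorem~\ref{T:twists}, the height may be far larger than that.

For the family of all elliptic curves over $\Q$ ordered by naive height, Bhargava and Shankar computed the average size of $\Sel_n E$ for $n \le 5$, and showed that at least 83\% of the curves have rank at most $1$ \cite{BS2,BS5}. Over $\F_q(t)$ with $\gcd(q,2n)=1$, Feng, Landesman, and Rains \cite{FLR} obtained the conjectured distribution of $\Sel_n E$ in a limit in which $q \to \infty$ before the height does. In Theorem~\ref{T:main} the field is fixed.

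\subsection{Method}

Section~\ref{S:primes} shows that for a typical pair $(E,d)$, all fields of bounded degree that ramify only at the primes of $d$ and of the discriminant of $E$ satisfy a strong form of the Chebotarev density theorem. This rests on a theorem of Lemke Oliver and Smith \cite{LOS}. We may then vary the prime factors of $d$ in short intervals, as in \cite{Kan,SmiII}. Section~\ref{S:2-Selmer} treats $\Sel_2$ with a Markov chain of the kind introduced by Swinnerton-Dyer \cite{SD} and by Klagsbrun, Mazur, and Rubin \cite{KMR14}; Park \cite{Par} used such a chain with the Riemann hypothesis over function fields.

The higher Selmer groups occupy Sections \ref{S:matrix} and~\ref{S:higher}. We follow Smith's idea of taking iterated differences over a grid of twists \cite{SmiI}. Our formula for the last difference generalizes a known description of how the Cassels--Tate pairing on $\Sel_2$ changes under twisting \cite{Smi16,Mor}. We take differences not of the pairings, which are defined only on part of the grid, but of one matrix over a group ring that presents all the Selmer groups, in the spirit of \cite{MR05}. The Cauchy--Schwarz inequality then suffices for equidistribution.

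\section{The prime factors of a random twist}
\label{S:primes}

\subsection{Notation}
\label{S:notation}

Fix a function $Y=Y(E)$ with $\log Y(E) \ge \phi(\log H(E))$. Choose $E$ uniformly among the curves with $X^{1/2} \le H(E) \le X$, and then choose $d$ uniformly with $|d| \le Y$. The notation $o(1)$ and the phrase \defi{with high probability} refer to $X \to \infty$. Let $\Delta$ be the discriminant of a model realizing $H(E)$. Define
\[
 \lambda \colonequals \log\log Y, \qquad \Lambda \colonequals \log\log XY, \qquad \delta \colonequals \exp(-\Lambda), \qquad x_0 \colonequals \exp(\Lambda^3).
\]
The hypothesis on $\phi$ implies that, uniformly in $E$,
\begin{equation}
\label{E:lambda}
 \lambda \to \infty \quad \text{and} \quad \log \Lambda = o(\lambda).
\end{equation}

Fix a finite set of places $\Sigma_0$ containing the archimedean places, the primes above $2$, and generators of the class group. Let $\fs$ be the product of the primes in $\Sigma_0$. For a finite set $\Sigma \supseteq \Sigma_0$, let $k_\Sigma$ be the maximal abelian extension of $k$ of exponent $2$ unramified outside $\Sigma$; it has degree $2^{\#\Sigma}$. The \defi{type} of a prime $\fp \nmid \Delta$ is $\dim_{\F_2} E(k_\fp)[2]$. Thus $\fp$ has type $0$, $1$, or $2$ according as $\Frob_\fp$ has order $3$, $2$, or $1$ on $E[2]$.

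\subsection{Typical curves}

\begin{lemma}
\label{L:count}
Each of $\EE$ and $\EE^0$ contains $\asymp X^{5/6}$ curves of naive height at most $X$.
\end{lemma}

\begin{proof}
The models of height at most $X$ are parametrized by a box of $\asymp X^{5/6}$ pairs $(A,B)$. A positive proportion of the pairs are coprime and have all conjugates of $A$ and $B$ at least half as large as the box permits. Two such pairs in the same twist class differ by $(u^2,u^3)$ for a unit $u$ with bounded conjugates, and there are $O(1)$ such units.
\end{proof}

\begin{lemma}
\label{L:typical}
For squarefree $\fa$, we have $\Prob(\fa \text{ divides } \Delta) \ll |\fa|^{-1/3}$ and $\Prob(\fa \text{ divides } \fd) \ll |\fa|^{-1}$. Moreover, with high probability,
\begin{enumerate}[\upshape (a)]
\item $\Gal(k(E[2])/k) \simeq S_3$;
\item $\Delta$ has at most $\Lambda^{11/10}$ prime factors;
\item $\dim \Sel_2 E + \#\{\fp : \ord_\fp \Delta \ge 2\} \le \lambda^{1/2}$;
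\item there is a prime $\fp_0 \notin \Sigma_0$ with $|\fp_0| \le x_0$, $\ord_{\fp_0} \Delta=1$, and $\fp_0 \nmid \fd$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $d \mapsto \fd$ is onto the squarefree ideals whose class is a square, and its fibers have the same finite size. So the number of $d$ with $|d| \le Y$ is asymptotic to a positive multiple of $Y$. The bound for $\fd$ follows, even conditionally on $E$.

By Lemma~\ref{L:count}, we may bound probabilities concerning $E$ by counting in the box of pairs $(A,B)$. For fixed $A$, the condition $\fa \mid \Delta$ puts $B$ in $O(2^{\omega(\fa)})$ classes modulo $\fa$, where $\omega$ counts prime factors. Each class contains $O(X^{1/2}/|\fa|+1)$ values of $B$. Since $\fa \mid \Delta$ forces $|\fa| \ll X$, the bound for $\Delta$ follows.

Part (a) is Hilbert's irreducibility theorem. For $|\fp| \le X^{1/6}$, the probabilities that $\fp$ and $\fp^2$ divide $\Delta$ are $O(|\fp|^{-1})$ and $O(|\fp|^{-2})$, and $\Delta$ has $O(1)$ larger prime factors. The average of $\#\Sel_2 E$ is bounded, by \cite{BS2} for $\Q$ and by \cite{Sha} in general. So (b) and (c) follow from Markov's inequality.

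As $X \to \infty$, the events $\ord_\fp \Delta=1$ for finitely many $\fp \nmid 6$ become independent in the box, with probabilities $\gg 1/|\fp|$. Since $\sum 1/|\fp|$ diverges, for each fixed $Z$ one of these events with $Z < |\fp| \le x_0$ occurs with high probability. The first such prime divides $\fd$ with probability $O(1/Z)$. This proves (d).
\end{proof}

\subsection{The Chebotarev density theorem}

Let $D_K$ be the absolute value of the discriminant of a number field $K$. We use the following form of the main analytic result of \cite{LOS}.

\begin{theorem}[Lemke Oliver--Smith]
\label{T:LOS}
Fix $k$, $n$, and $\epsilon>0$. There are a constant $C$ and a set of \defi{exceptional} fields, of which $O(D^\epsilon)$ have discriminant at most $D$, with the following property. If $K/k$ is a nontrivial Galois extension of degree at most $n$ that is not exceptional, and $\psi$ is a faithful irreducible character of $\Gal(K/k)$, then
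\[
 \Bigl| \sum_{|\fp| \le x} \psi(\Frob_\fp) \Bigr| \le C x \exp\bigl(-\sqrt{\log x}/C\bigr) \qquad \text{for all } x \ge (\log D_K)^C .
\]
\end{theorem}

Sums of this kind run over unramified primes. Call an ideal $\fm$ \defi{$n$-regular} if the character $\psi$ of every nontrivial irreducible complex representation of $G_k$ that has image of order at most $n$ and ramifies at no prime outside $\fm$ satisfies
\begin{equation}
\label{E:regular}
 \Bigl| \sum_{|\fp| \le x} \psi(\Frob_\fp) \Bigr| \le x \exp\bigl(-(\log x)^{2/5}\bigr) \qquad \text{for all } x \ge x_0 .
\end{equation}
A divisor of an $n$-regular ideal is $n$-regular.

\begin{lemma}
\label{L:regular}
Fix $n$ and $s$. Let $\fm_1,\ldots,\fm_s$ be random nonzero ideals of norm $O(XY)$, not necessarily independent. Suppose that $\Prob(\fa \text{ divides } \fm_i) \ll |\fa|^{-1/3}$ for all $i$ and all squarefree $\fa$. Then $\fm_1 \cdots \fm_s$ is $n$-regular with high probability.
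\end{lemma}

\begin{proof}
Let $K/k$ be Galois of degree at most $n$, and let $\fr$ be the product of its ramified primes, so that $D_K \ll |\fr|^n$. If $\fr$ divides $\fm_1 \cdots \fm_s$, then some divisor of $\fr$ of norm at least $|\fr|^{1/s}$ divides some $\fm_i$. This has probability
\[
 \ll 2^{\omega(\fr)} |\fr|^{-1/(3s)} \ll D_K^{-1/(4ns)} .
\]
Apply Theorem~\ref{T:LOS} with $\epsilon=1/(8ns)$. The sum of these probabilities over the exceptional $K$ converges. So outside an event of arbitrarily small probability, the exceptional $K$ with $\fr \mid \fm_1 \cdots \fm_s$ lie in a fixed finite set. For those fields, the classical Chebotarev theorem with error term gives \eqref{E:regular} once $X$ is large. Any other $K$ with $\fr \mid \fm_1 \cdots \fm_s$ has $(\log D_K)^C \le \exp(O(\Lambda)) \le x_0$, so its faithful irreducible characters satisfy \eqref{E:regular}. Every $\psi$ is faithful on the Galois group of the field that it cuts out.
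\end{proof}

In particular, for each fixed $n$, the ideal $\fs \Delta \fd$ is $n$-regular with high probability. Divide $(x_0,\infty)$ into consecutive \defi{short intervals} of the form $(x,(1+\delta)x]$.

\begin{lemma}
\label{L:Chebotarev}
Fix $n$. Let $\fm$ be $2n$-regular, with $\log |\fm| \ll \log XY$. Let $K/k$ be Galois of degree at most $n$, ramified at no prime outside $\fm$. Let $\Sigma \supseteq \Sigma_0$ be a set of $O(\Lambda^{11/10})$ places whose primes divide $\fm$. Let $\mathcal C$ be a conjugacy class of $\Gamma \colonequals \Gal(K k_\Sigma/k)$. Among the primes with norm in a given short interval, the proportion with $\fp \nmid \fm$ and $\Frob_\fp \in \mathcal C$ is $(1+O(\delta))\,\#\mathcal C/\#\Gamma$.
\end{lemma}

\begin{proof}
The kernel of $\Gamma \to \Gal(K/k)$ is central and killed by $2$, so every irreducible representation of $\Gamma$ has image of order at most $2n$. Expand the indicator function of $\mathcal C$ in characters, and use \eqref{E:regular} and the prime ideal theorem. The $O(\exp \Lambda)$ primes dividing $\fm$ can be absorbed into the error. The relative error is
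\[
 \ll \#\Gamma \cdot \delta^{-1} (\log x) \exp\bigl(-(\log x)^{2/5}\bigr).
\]
This is $O(\delta)$, because $\log \#\Gamma \ll \Lambda^{11/10}$ and $(\log x)^{2/5} \ge \Lambda^{6/5}$.
\end{proof}

\subsection{Varying the primes}

Call a prime \defi{large} if its norm exceeds $x_0$, and \defi{small} otherwise. A \defi{cell} is the set of primes with norm in a given short interval and with a given ideal class modulo squares. The \defi{shape} of $d$ consists of the set of small primes dividing $\fd$ and the multiset of cells of the large ones. A shape is \defi{good} if its cells are distinct and every ideal of that shape has norm at most $Y$. Conditionally on $E$ and on a good shape, the large primes of $\fd$ are independent and uniform in their cells.

\begin{lemma}
\label{L:shape}
With high probability, the shape of $d$ is good, only $o(\lambda)$ primes of $\fd$ are small or divide $\Delta$, and the numbers of large primes of $\fd$ of types $0$, $1$, $2$ are $\lambda/3+o(\lambda)$, $\lambda/2+o(\lambda)$, $\lambda/6+o(\lambda)$.
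\end{lemma}

\begin{proof}
By the Hardy--Ramanujan theorem for ideals, $\fd$ has $\lambda+o(\lambda)$ prime factors with high probability. The expected number of small ones is $O(\log\log x_0)$, which is $o(\lambda)$ by \eqref{E:lambda}. The expected number of pairs of prime factors in a common cell is $O(\lambda\delta)=o(1)$. Moving the large primes within their cells changes $|d|$ by a factor at most $(1+\delta)^{2\lambda}=1+o(1)$. So the shape is good with high probability.

Condition on $E$ and the shape. We may assume that Lemma~\ref{L:typical}(a)--(d) hold and that $\fs\Delta$ is $12$-regular. The only quadratic extension of $k$ in $k(E[2])$ is $k(\sqrt\Delta)$, which ramifies at $\fp_0$. So $k(E[2])$ and $k_{\Sigma_0}$ are linearly disjoint. By Lemma~\ref{L:Chebotarev}, a random prime in a cell has type $0$, $1$, $2$ with probabilities $1/3$, $1/2$, $1/6$, up to $O(\delta)$. Apply the law of large numbers.
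\end{proof}

\begin{lemma}
\label{L:alpha}
Let $\Sigma \supseteq \Sigma_0$ be finite.
\begin{enumerate}[\upshape (a)]
\item A class $d$ is determined by $\fd$ and by its image in $\prod_{v \in \Sigma} k_v^\times/k_v^{\times 2}$.
\item If distinct primes $\fp,\fp' \notin \Sigma$ have the same Frobenius in $k_\Sigma$, then there is a unique $\alpha(\fp,\fp') \in k^\times/k^{\times 2}$ that is a square at each $v \in \Sigma$ and has odd valuation exactly at $\fp$ and $\fp'$.
\end{enumerate}
\end{lemma}

\begin{proof}
\hfill
\begin{enumerate}[\upshape (a)]
\item The ratio of two such classes defines an unramified extension in which generators of the class group split. This extension is trivial.
\item By class field theory, the idele consisting of uniformizers at $\fp$ and $\fp'$ is the product of an element of $k^\times$, a square, and an element of $\prod_{v \notin \Sigma} \calO_v^\times$. Uniqueness follows from (a).\qedhere
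\end{enumerate}
\end{proof}

Set $\alpha(\fp,\fp) \colonequals 1$. Suppose that we have conditioned on $E$, on a good shape, on all the large primes of $\fd$ except $\fp_1,\ldots,\fp_t$, and on the event that each $\fp_i$ lies in a specified subset of its cell. Let $\Sigma \supseteq \Sigma_0$ be a finite set that contains the other primes of $\fd$ and no possible value of any $\fp_i$. To \defi{condition at $\Sigma$} means to condition also on the Frobenius of each $\fp_i$ in $k_\Sigma$, and on the image of $d$ in $\prod_{v \in \Sigma} k_v^\times/k_v^{\times 2}$. By Lemma~\ref{L:alpha}, each tuple $(\fp_1,\ldots,\fp_t)$ with the given Frobenius elements then comes from exactly one $d$. So the $\fp_i$ remain independent and uniform on their sets of possible values, and replacing $\fp_i$ by $\fp_i'$ multiplies $d$ by $\alpha(\fp_i,\fp_i')$.

\section{The $2$-Selmer group}
\label{S:2-Selmer}

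Identify $E^d[2]$ with $E[2]$. Each $\HH^1(k_v,E[2])$ carries a nondegenerate quadratic form, and the sum of these forms vanishes on $\HH^1(k,E[2])$ \cite[\S4]{PR}. The Kummer image of every twist of $E$ is maximal isotropic for the same form \cite[Lemma~5.2]{KMR13}. We also need two facts about primes $\fp \nmid 2$, from \cite[Lemmas 2.10 and~2.11]{MR10}. If $\ord_\fp \Delta \le 1$ and $\fp \nmid \fd$, then $E$ and $E^d$ have the same Kummer image at $\fp$. If $\fp \nmid \Delta$ and $\fp \mid \fd$, then their Kummer images meet trivially.

At a prime of type $0$, we have $\HH^1(k_\fp,E[2])=0$. At a prime of type $1$, this group is a hyperbolic plane, whose two isotropic lines are the unramified line and the common Kummer image of the ramified twists.

\begin{lemma}
\label{L:switch}
Let $S \subseteq \HH^1(k,E[2])$ be a Selmer group defined by maximal isotropic local conditions, with the unramified condition at a prime $\fp$ of type $1$. Switching to the other line at $\fp$ increases $\dim S$ by $1$ if $S$ maps to $0$ in $\HH^1(k_\fp,E[2])$, and decreases it by $1$ otherwise.
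\end{lemma}

\begin{proof}
Drop the condition at $\fp$. The image of the resulting group in $\HH^1(k_\fp,E[2])$ is a line, by Poitou--Tate duality, and it is isotropic. It is the unramified line if and only if $S$ has nonzero image.
\end{proof}

Under $\Qdist$, the $2$-torsion of the middle term has dimension $r$ with probability
\[
 \pi(r) \colonequals \prod_{j \ge 0} (1+2^{-j})^{-1} \prod_{j=1}^r \frac{2}{2^j-1};
\]
see \cite[\S5.5]{BKLPR} and \cite[Proposition~2.6]{PR}.

\begin{proposition}
\label{P:2-Selmer}
For each $r \ge 0$, the random variable $\Prob(\dim \Sel_2 E^d = r \mid E)$ tends to $\pi(r)$ in probability.
\end{proposition}

\begin{proof}
Condition on $E$, on the shape, and on the set of large primes of $\fd$ that have type $2$ or divide $\Delta$. Let $\fp_1,\ldots,\fp_t$ be the remaining large primes. Let $\Sigma$ consist of $\Sigma_0$, the primes with $\ord_\fp \Delta \ge 2$, and the primes of $\fd$ other than the $\fp_i$. By Lemmas \ref{L:typical} and~\ref{L:shape}, we may assume that the shape is good, that Lemma~\ref{L:typical}(a)--(d) hold, and that
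\[
 t = 5\lambda/6+o(\lambda), \qquad \#\Sigma = \lambda/6+o(\lambda).
\]
Note that $\fp_0 \notin \Sigma$. Condition at $\Sigma$.

Let $S_i$ be the Selmer group defined by the Kummer images of $E^d$ at $\Sigma \cup \{\fp_1,\ldots,\fp_i\}$ and by those of $E$ elsewhere. By the facts recalled above, $S_i$ depends only on $\fp_1,\ldots,\fp_i$, and $S_t=\Sel_2 E^d$. Kummer images have dimension at most $2$ away from $2$, so
\[
 \dim S_0 \le \dim \Sel_2 E + 2\,\#\Sigma + O(1) \le \lambda/3+o(\lambda).
\]

Fix $\fp_1,\ldots,\fp_{i-1}$, and suppose that $\fs\Delta\fd/(\fp_i \cdots \fp_t)$ is $48$-regular. Let $r=\dim S_{i-1}$. Since $\HH^1(S_3,E[2])=0$ for the symmetric group $S_3$, each nonzero $x \in S_{i-1}$ cuts out an extension whose Galois group is the full affine group of $E[2]$, the symmetric group on four letters. Its only quadratic subextension is $k(\sqrt\Delta)$, which ramifies at $\fp_0$. So this extension, like $k(E[2])$, is linearly disjoint from $k_\Sigma$.

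By Lemma~\ref{L:Chebotarev}, the prime $\fp_i$ has type $1$ with probability $3/5+O(\delta)$. In that case $x$ vanishes at $\fp_i$ if Frobenius is a transposition, and does not vanish if it is a $4$-cycle. These have conditional probability $1/2+O(\delta)$ each. Average the sign $(-1)^{x_{\fp_i}}$ over $x \in S_{i-1}$, identifying the unramified line with $\F_2$. This shows that all of $S_{i-1}$ vanishes at $\fp_i$ with conditional probability $2^{-r}+O(\delta)$. By Lemma~\ref{L:switch}, $\dim S_i$ equals $r-1$, $r$, $r+1$ with probabilities
\begin{equation}
\label{E:chain}
 \tfrac35 (1-2^{-r}), \qquad \tfrac25, \qquad \tfrac35\, 2^{-r},
\end{equation}
up to $O(\delta)$.

We can therefore couple $(\dim S_i)$ to the Markov chain \eqref{E:chain} so that they differ with probability at most $O(t\delta)$ plus the probability that $\fs\Delta\fd$ is not $48$-regular. On average over the conditioning, this is $o(1)$.

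The chain is irreducible and aperiodic. It has stationary distribution $\pi$, since $\pi(r+1)(1-2^{-r-1})=\pi(r)2^{-r}$. Its drift is at most $-9/16$ when $r \ge 5$, and $\frac{9}{16} \cdot \frac34 > \frac13$. So with high probability it reaches $\{0,\ldots,4\}$ within $3\lambda/4$ steps. The number of remaining steps tends to infinity, so the final distribution tends to $\pi$.
\end{proof}

\section{A matrix for a grid of twists}
\label{S:matrix}

\subsection{The Cassels--Tate pairing}

Consider finite $G_k$-modules $U$ with \defi{local conditions}, that is, subgroups $\calL_v \subseteq \HH^1(k_v,U)$ equal to the unramified subgroup for almost all $v$. They define a Selmer group $\Sel U$. The Cartier dual $U^*$ is given the annihilators of the $\calL_v$. Call an exact sequence $0 \to U_1 \to U \to U_2 \to 0$ \defi{strict} if the local conditions on $U_1$ and $U_2$ are the preimages and images of those on $U$.

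\begin{theorem}[Morgan--Smith \cite{MS}]
\label{T:MS}
Each strict exact sequence has a bilinear pairing $\CT \colon \Sel U_2 \times \Sel U_1^* \to \Q/\Z$ with the following properties.
\begin{enumerate}[\upshape (a)]
\item Its left and right kernels are the images of $\Sel U$ and $\Sel U^*$.
\item If $(f_1,f,f_2)$ is a morphism of strict sequences respecting local conditions, then $\CT(f_2 x,y)=\CT(x,f_1^* y)$.
\item Represent $x$ and $y$ by cocycles. Lift $x$ to a cochain $f$ with values in $U$, and at each $v$ lift it to a local cocycle $f_v$ with class in $\calL_v$. If $\theta$ is a $2$-cochain with values in $\bar k^\times$ such that $\partial\theta=\partial f \cup y$, then
\[
 \CT(x,y)=\sum_v \inv_v\bigl((f-f_v) \cup y - \theta\bigr).
\]
\end{enumerate}
\end{theorem}

For $0 \to E[2] \to E[2^{e+1}] \to E[2^e] \to 0$ with the Kummer conditions, formula (c) defines the classical pairing of the images of $x$ and $y$ in $\Sha$ (see \cite{MS} and \cite[\S12.2]{PS}). The classical pairing is alternating \cite{Cas}. We identify $\frac12\Z/\Z$ and $\mu_2$ with $\F_2$.

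\subsection{Construction of the matrix}
\label{S:construction}

In the rest of Section~\ref{S:matrix}, nothing is random. Fix $e \ge 1$, a finite set $\Sigma \supseteq \Sigma_0$, disjoint finite nonempty sets $P_1,\ldots,P_e$ of primes outside $\Sigma$, and an elliptic curve $E_*$. Assume that
\begin{itemize}
\item $\Gal(k(E_*[2])/k) \simeq S_3$, and $E_*$ has good reduction outside $\Sigma \cup \bigcup P_i$;
\item at each prime in $\bigcup P_i$, the module $E_*[2]$ is unramified and Frobenius has order $3$ on it;
\item primes in the same $P_i$ have the same Frobenius in $k_\Sigma$.
\end{itemize}
Let $G$ be the Galois group over $k$ of the field generated by the $\sqrt{\alpha(\fp,\fp')}$ with $\fp,\fp'$ in a common $P_i$. The places in $\Sigma$ split completely in this field. Let
\[
 R \colonequals (\Z/2^{e+1}\Z)[G],
\]
a finite local ring with residue field $\F_2$. Let $T$ be the $2$-adic Tate module of $E_*$, and let $r \colonequals \dim \Sel_2 E_*$.

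If $N$ is a finite $R$-module, then $T \otimes N$ is a $G_k$-module whose composition factors are all $E_*[2]$. Let $N^\vee \colonequals \Hom(N,\Q/\Z)$. Since $G$ is killed by $2$, the Weil pairing identifies $(T \otimes N)^*$ with $T \otimes N^\vee$. For $v \in \Sigma$, the decomposition group acts trivially on $N$. A free resolution of the abelian group $N$ then gives a Kummer sequence
\begin{equation}
\label{E:Kummer}
 0 \to E_*(k_v) \otimes N \to \HH^1(k_v,T \otimes N) \to \Tor_1^\Z\bigl(\HH^1(k_v,E_*),N\bigr) \to 0,
\end{equation}
functorial in $N$. Take its first term as the local condition at $v \in \Sigma$, and take the unramified condition at $v \notin \Sigma$. Write $\Sel(N)$ for the resulting Selmer group of $T \otimes N$.

\begin{lemma}
\label{L:functor}
\hfill
\begin{enumerate}[\upshape (a)]
\item The functor $N \mapsto T \otimes N$ takes short exact sequences to strict ones, and the local conditions for $N$ and $N^\vee$ are annihilators of each other.
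\item The functor $N \mapsto \Sel(N)$ is left exact.
\item If $G$ acts on $N=\Z/2^j\Z$ through $\chi \colon G \to \{\pm1\}$, where $j \le e+1$, then $\Sel(N)$ is the $2^j$-Selmer group of the twist $E_*^\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
\hfill
\begin{enumerate}[\upshape (a)]
\item For $v \in \Sigma$, the first term of \eqref{E:Kummer} is right exact in $N$ and the last is left exact, which gives strictness. Duality reduces to cyclic groups $N$, where it is Tate's local duality for $E_*$. For $v \in \bigcup P_i$, all the cohomology of $E_*[2]$ over $k_v$ vanishes, and hence so does that of $T \otimes N$. At the other $v$, the module $T \otimes N$ is unramified and $v \nmid 2$, so both claims are standard properties of unramified cohomology.
\item This follows from (a) and the vanishing of $\HH^0(k,T \otimes N)$ for all $N$.
\item At $v \in \Sigma$, the character $\chi$ is trivial. At $v \in \bigcup P_i$, the local cohomology is $0$. At the other $v$, the twist has good reduction and $v \nmid 2$.\qedhere
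\end{enumerate}
\end{proof}

\begin{proposition}
\label{P:matrix}
There is a matrix $M \in \Mat_r(R)$ with the following properties.
\begin{enumerate}[\upshape (a)]
\item Functorially in $N$, we have $\Sel(N)=\{x \in N^r : xM=0\}$.
\item Let $0 \to N_1 \to N \to N_2 \to 0$ be exact, let $x \in \Sel(N_2)$, and let $y \in \Sel(N_1^\vee)$. If $\tilde x \in N^r$ lifts $x$, then $\CT(x,y)=\langle \tilde x M, y \rangle$ for the evaluation pairing between $N_1^r$ and $(N_1^\vee)^r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $W \colonequals \Sel(R^\vee)^\vee$. Dualizing a presentation of $N^\vee$ and using left exactness gives
\[
 \Sel(N)=\Hom_R(N^\vee,\Sel(R^\vee))=\Hom_R(W,N).
\]
Taking $N=\F_2$ shows that $W$ has a minimal set of generators $w_1,\ldots,w_r$. So there is an exact sequence
\begin{equation}
\label{E:presentation}
 0 \to J \to R^r \to W \to 0
\end{equation}
in which $J$ maps to $0$ in $\F_2^r$. Pair the identity element of $\Sel(W)=\Hom_R(W,W)$ with $\Sel(J^\vee)=(J \otimes_R W)^\vee$, using $\CT$ for \eqref{E:presentation}. This gives an element $\sum_b m_b \otimes w_b$ of $J \otimes_R W$. Let $M$ be the matrix with columns $m_1,\ldots,m_r$.

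In the situation of (b), the lift $\tilde x \colon R^r \to N$ defines a morphism from \eqref{E:presentation} to the given sequence. By Theorem~\ref{T:MS}(b), we get $\CT(x,y)=\sum_b \langle \tilde x(m_b),y(w_b) \rangle$, which is the formula in (b).

For (a), it remains to show that the $m_b$ generate $J$. If not, some nonzero homomorphism $\mu \colon J \to \F_2$ kills them all. Push out \eqref{E:presentation} along $\mu$. For the resulting extension, the identity of $W$ lies in the left kernel of $\CT$, by the formula just proved. By Theorem~\ref{T:MS}(a), the extension splits. So $\mu$ extends to $R^r$. But every $R$-linear map $R^r \to \F_2$ vanishes on $J$, a contradiction.
\end{proof}

\subsection{Variation with the last prime}

Suppose that pairs $(\fp_i,\fp_i') \in P_i^2$ have been chosen for $i \le j$. Let $\chi_i \colon G \to \F_2$ be the additive character of $\alpha(\fp_i,\fp_i')$. Define
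\[
 R_j \colonequals \F_2[g_1,\ldots,g_j]/(g_1^2-1,\ldots,g_j^2-1), \qquad \nu_j \colonequals (1+g_1) \cdots (1+g_j).
\]
Make $R_j$ an $R$-algebra by $\sigma \mapsto \prod_i g_i^{\chi_i(\sigma)}$, and let $M_j$ be the image of $M$ in $\Mat_r(R_j)$. Then $M_0=0$. For $a \ne b$, let $A_{ab} \in \Mat_r(\F_2)$ have entries $1$ at $(a,b)$ and $(b,a)$, and $0$ elsewhere. These matrices span the alternating ones.

\begin{proposition}
\label{P:variation}
Suppose that $j<e$ and $M_j=0$. There is a Galois extension $K/k$ containing $k(E_*[2])$, of degree bounded in terms of $r$ and $j$, and unramified outside $\Sigma \cup \{\fp_1,\fp_1',\ldots,\fp_j,\fp_j'\}$, together with a class function
\[
 C \colon \{\sigma \in \Gal(K/k) : \sigma \text{ has order $3$ on } E_*[2]\} \to \Mat_r(R_j),
\]
such that the following hold.
\begin{enumerate}[\upshape (a)]
\item For every choice of the next pair $(\fp,\fp') \in P_{j+1}^2$,
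\[
 M_{j+1}=(1+g_{j+1})\bigl(C(\Frob_\fp)+C(\Frob_{\fp'})\bigr).
\]
\item Suppose that $\fp_i \ne \fp_i'$ for all $i \le j$. Then for any $a \ne b$, there is a commutator $z \in G_k$, acting trivially on $E_*[2]$, such that $C(\sigma z)=C(\sigma)+\nu_j A_{ab}$ for all $\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify $R_j$ with $R_j^\vee$ by taking the coefficient of $1$ in a product. Then $U \colonequals E_*[2] \otimes R_j$ has an invariant perfect pairing $\langle\;,\;\rangle$ with values in $\F_2$. Since $M_j=0$, we have $\Sel(R_j)=R_j^r$. Fix cocycles $x_1,\ldots,x_r \colon G_k \to U$ representing the standard basis.

\emph{Construction of $C$.}
Let $x=gx_a$ and $y=x_b$, where $g$ is a monomial in the $g_i$ and $1 \le a,b \le r$. The class of $x \cup y$ in $\HH^2(k,\mu_2)$ is locally trivial, so it is trivial. Choose a cochain $\gamma \colon G_k \to \F_2$ with $\partial\gamma=x \cup y$. At each $v \in \bigcup P_i$, the local cohomology of $U$ vanishes, so locally $x=\partial u_v$ for a unique $u_v \in U$. Then
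\[
 \psi_v \colonequals u_v \cup y + \gamma
\]
is a character of $G_{k_v}$. At each $v \notin \Sigma$ other than the chosen primes $\fp_i,\fp_i'$, the module $U$ is unramified and $x$ and $y$ vanish on inertia, so $\gamma$ restricts to a character of inertia.

For each prime $v \notin \Sigma$, some quadratic character of $G_k$ ramifies at $v$ and at no other place outside $\Sigma_0$. After adding finitely many of these to $\gamma$, we may assume that $\psi_v$ is unramified at the chosen primes, and that $\gamma$ vanishes on inertia at every other $v \notin \Sigma$. Then $\psi_v$ is unramified for all $v \in \bigcup P_i$.

The formula
\[
 \sigma \cdot (s,u,t) \colonequals \bigl(s+\langle x(\sigma),\sigma u \rangle+t\gamma(\sigma),\; \sigma u+t y(\sigma),\; t\bigr)
\]
defines an action of $G_k$ on $\F_2 \oplus U \oplus \F_2$. Let $K$ be the field cut out by these actions for all $g,a,b$. It has the stated degree and ramification. If $\sigma$ has order $3$ on $E_*[2]$, then $\sigma-1$ is invertible on $U$, and we set
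\[
 c_{x,y}(\sigma) \colonequals \gamma(\sigma)+\bigl\langle (\sigma-1)^{-1}x(\sigma),\,y(\sigma) \bigr\rangle .
\]
This vanishes if and only if $\sigma$ fixes a vector with $t=1$, so it is a class function. Define
\[
 C(\sigma)_{ab} \colonequals \sum_g c_{gx_a,x_b}(\sigma)\,g .
\]

\emph{Proof of} (a).
We may assume that $\fp \ne \fp'$. Let $\chi=\chi_{j+1}$ and $\varepsilon=1+g_{j+1}$. Since $M_j=0$, we have $M_{j+1}=\varepsilon M'$ with $M' \in \Mat_r(R_j)$. Consider the sequence
\[
 0 \to R_j \xrightarrow{\ \varepsilon\ } R_{j+1} \to R_j \to 0 .
\]
By Proposition~\ref{P:matrix}(b), the coefficient of $g$ in $M'_{ab}$ is $\CT(x,y)$, where $x=gx_a$ and $y=x_b$. We compute this with Theorem~\ref{T:MS}(c).

Let $f$ be $x$, viewed as a cochain with values in $U \oplus \varepsilon U=E_*[2] \otimes R_{j+1}$. Then $\partial f=\varepsilon(\chi \cup x)$, so we may take $\theta=\chi \cup \gamma$. There are three kinds of places.
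\begin{itemize}
\item If $v \in \Sigma$, then $\chi$ is locally zero. We may take $f_v=f$, and the local term is $0$.
\item If $v \notin \Sigma \cup \bigcup P_i$, then all the cochains in the local term are inflated from the Galois group of the residue field, so its invariant is $0$.
\item If $v \in \bigcup P_i$, we may take $f_v=f+\varepsilon(\chi \cup u_v)$. The local term is $\inv_v(\chi \cup \psi_v)$. Since $\psi_v$ is unramified, this is $0$ unless $\chi$ ramifies, that is, unless $v \in \{\fp,\fp'\}$. In that case it is $\psi_v(\Frob_v)=c_{x,y}(\Frob_v)$.
\end{itemize}
Thus $M'=C(\Frob_\fp)+C(\Frob_{\fp'})$.

\emph{Proof of} (b).
Let $F$ be the field cut out by $U$. Each $\chi_i$ ramifies at $\fp_i$, while $E_*[2]$ and the other $\chi_{i'}$ do not. So $\Gal(F/k)=S_3 \times (\Z/2\Z)^j$. We claim that the homomorphism
\[
 (x_1,\ldots,x_r) \colon G_F \to U^r
\]
is surjective. Its image is stable under $S_3$ and under $R_j$. By Nakayama's lemma, it suffices to show that the induced map to $E_*[2]^r$ is surjective. That map is given by a basis of $\Sel_2 E_*$. Since $E_*[2]$ is absolutely irreducible, failure of surjectivity would give a nonzero element of $\Sel_2 E_*$ vanishing on $G_F$. But $\HH^1(\Gal(F/k),E_*[2])=0$, because a normal subgroup of order $3$ has no invariants. This proves the claim.

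Let $t_1,t_2$ be a basis of $E_*[2]$. Choose $\tau_1,\tau_2 \in G_F$ with $x_a(\tau_1)=t_1 \otimes \nu_j$ and $x_b(\tau_2)=t_2 \otimes 1$, and with all other values $x_i(\tau_1)$ and $x_i(\tau_2)$ equal to $0$. Let $z$ be their commutator. It acts trivially on $U$, and every $x_i$ vanishes on it. For each triple $(x,y,\gamma)$ above, we therefore have $c_{x,y}(\sigma z)=c_{x,y}(\sigma)+\gamma(z)$, where
\[
 \gamma(z)=\langle x(\tau_1),y(\tau_2) \rangle+\langle x(\tau_2),y(\tau_1) \rangle .
\]
This is $1$ if $(x,y)$ is $(gx_a,x_b)$ or $(gx_b,x_a)$, and $0$ otherwise. Since $\sum_g g=\nu_j$, part (b) follows.
\end{proof}

\section{The higher Selmer groups}
\label{S:higher}

\subsection{Equidistribution of the matrix}
\label{S:equidistribution}

Return to the random pair $(E,d)$ of Section~\ref{S:notation}, and fix $e \ge 1$. Condition on $E$, on the shape, and on the types of the large primes of $\fd$. We may assume the conclusions of Lemmas \ref{L:typical} and~\ref{L:shape}. Select $e$ cells whose primes $\fp_1,\ldots,\fp_e$ have type $0$, and condition on all the other primes of $\fd$. Let $\Sigma$ consist of these other primes, the primes dividing $\Delta$, and $\Sigma_0$. Then $\#\Sigma \ll \Lambda^{11/10}$. Condition at $\Sigma$.

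Call the result of all this conditioning a \defi{grid}. On a grid, $\vec\fp=(\fp_1,\ldots,\fp_e)$ is uniform on a product $P_1 \times \cdots \times P_e$. Fix one tuple $(\fp_1^*,\ldots,\fp_e^*)$, and let $E_*$ be the corresponding twist of $E$. The hypotheses of Section~\ref{S:construction} hold. The twist corresponding to $\vec\fp$ is $E_*^{\chi_{\vec\fp}}$, where $\chi_{\vec\fp} \colon G \to \{\pm1\}$ is the character of $\prod_i \alpha(\fp_i,\fp_i^*)$. Define
\[
 M(\vec\fp) \colonequals \chi_{\vec\fp}(M) \in \Mat_r(\Z/2^{e+1}\Z).
\]
By Lemma~\ref{L:functor}(c), every twist in the grid has $2$-Selmer rank $r$; call this the \defi{rank} of the grid.

\begin{proposition}
\label{P:equidistribution}
Fix $r$. Let $A \in \Mat_r(\F_2)$ be a uniformly random alternating matrix, independent of $\vec\fp$. Outside a set of grids of probability $o(1)$, on each grid of rank $r$ the distributions of $M(\vec\fp)$ and $M(\vec\fp)+2^eA$ are at total variation distance $o(1)$.
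\end{proposition}

\begin{proof}
The additive group $\Mat_r(\Z/2^{e+1}\Z)$ is fixed, so it suffices to compare Fourier coefficients. They agree at characters that are trivial on all $2^eA_{ab}$. Let $\xi$ be a character with $\xi(2^eA_{ab})=-1$ for some $a \ne b$. We must show that $\Phi_0(\vec\fp) \colonequals \xi(M(\vec\fp))$ has mean $o(1)$.

For $j=1,\ldots,e-1$ in turn, choose a random pair $(\fp_j,\fp_j')$ as follows. Suppose that the earlier pairs satisfy $M_{j-1}=0$, so that Proposition~\ref{P:variation} provides a function $C$. Choose $\fp_j$ uniformly in $P_j$, and then choose $\fp_j'$ uniformly among the primes in $P_j$ with the same value of $C(\Frob)$. Proposition~\ref{P:variation}(a) gives $M_j=0$, so the process continues. Define
\[
 \Phi_j(\fp_{j+1},\ldots,\fp_e) \colonequals \Phi_{j-1}(\fp_j,\fp_{j+1},\ldots,\fp_e)\, \overline{\Phi_{j-1}(\fp_j',\fp_{j+1},\ldots,\fp_e)} .
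\]
Let $\mu_j$ be the expectation, over the first $j$ pairs, of the absolute value of the mean of $\Phi_j$. To compute the mean of $\Phi_{j-1}$, average first over $\fp_j$ within each level set of $C(\Frob)$. The Cauchy--Schwarz inequality, applied to all the remaining averages, gives $\mu_{j-1}^2 \le \mu_j$. So it suffices to show that $\mu_{e-1}=o(1)$.

Fix the $e-1$ pairs, and let $K$ and $C$ be as in Proposition~\ref{P:variation} for $j=e-1$. Take any last pair $(\fp_e,\fp_e')$. For $I \subseteq \{1,\ldots,e\}$, let $\vec\fp_I$ be obtained from $\vec\fp$ by replacing $\fp_i$ with $\fp_i'$ for $i \in I$. For $\sigma \in G$,
\[
 \sum_I (-1)^{\#I} \chi_{\vec\fp_I}(\sigma)=\chi_{\vec\fp}(\sigma) \prod_{i=1}^e \bigl(1-(-1)^{\chi_i(\sigma)}\bigr) \equiv 2^e \prod_{i=1}^e \chi_i(\sigma) \pmod{2^{e+1}} .
\]
By linearity, $\sum_I (-1)^{\#I} M(\vec\fp_I)$ is $2^e$ times the coefficient of $g_1 \cdots g_e$ in $M_e$. The value of $\xi$ on this sum is $\Phi_{e-1}(\fp_e)/\Phi_{e-1}(\fp_e')$. Hence Proposition~\ref{P:variation}(a) gives
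\begin{equation}
\label{E:sign}
 \frac{\Phi_{e-1}(\fp_e)}{\Phi_{e-1}(\fp_e')}=
 \begin{cases}
 \phantom{-}1 & \text{if } C(\Frob_{\fp_e'})=C(\Frob_{\fp_e}),\\
 -1 & \text{if } C(\Frob_{\fp_e'})=C(\Frob_{\fp_e})+\nu_{e-1}A_{ab}.
 \end{cases}
\end{equation}

Let $n=n(r,e)$ bound the degree of $K/k$. Suppose that
\begin{equation}
\label{E:good pairs}
 \fp_j \ne \fp_j' \text{ for all } j<e, \quad \text{and} \quad \fs\Delta\,(\fd/\fp_e)\,\fp_1' \cdots \fp_{e-1}' \text{ is $2n$-regular}.
\end{equation}
This does not depend on $\fp_e$. The set $P_e$ consists of the primes in a short interval whose Frobenius in $Kk_\Sigma$ has order $3$ on $E[2]$ and has a prescribed image in $k_\Sigma$. Both conditions are preserved under multiplication by the commutator $z$ of Proposition~\ref{P:variation}(b). By Lemma~\ref{L:Chebotarev}, the distribution of $C(\Frob_{\fp_e})$ is therefore invariant, up to $O(\delta)$, under translation by $\nu_{e-1}A_{ab}$. By \eqref{E:sign}, the mean of $\Phi_{e-1}$ is $O(\delta)$.

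It remains to bound the probability that \eqref{E:good pairs} fails, with the grid now random as well. Each function $C$ takes $O(1)$ values, so on a given grid $\Prob(\fp_j=\fp_j') \ll 1/\#P_j$. By Lemma~\ref{L:Chebotarev}, $\#P_j \to \infty$ with high probability. On a given grid, $\fp_j'$ has the same distribution as $\fp_j$, which divides $\fd$. So $\fp_j'$ satisfies the hypothesis of Lemma~\ref{L:regular}, if we take it to be the unit ideal where it is undefined. That lemma, applied to $\fs,\Delta,\fd,\fp_1',\ldots,\fp_{e-1}'$, shows that \eqref{E:good pairs} fails with probability $o(1)$. By Markov's inequality, $\mu_{e-1}=o(1)$ outside a set of grids of probability $o(1)$.
\end{proof}

\subsection{Comparison with the model}

If $S$ is a $\Z_2$-module of co-finite type, let $r_j(S) \colonequals \dim_{\F_2} 2^{j-1}\bigl(S[2^j]\bigr)$ for $j \ge 1$. Let $\kappa(a,b)$ be the probability that a uniformly random alternating $a \times a$ matrix over $\F_2$ has kernel of dimension $b$. The following description of $\Qdist$ is well known; compare \cite{FLR,SmiI}.

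\begin{lemma}
\label{L:model}
If $S$ is the middle term of a sequence with distribution $\Qdist$, then $r_1(S),r_2(S),\ldots$ is a Markov chain with initial distribution $\pi$ and transition probabilities $\kappa$.
\end{lemma}

\begin{proof}
By \cite[Theorem~1.10 and \S5.4]{BKLPR}, $S$ is the limit in distribution of the kernel on $(\Q_2/\Z_2)^n$ of a Haar-random alternating matrix over $\Z_2$, where $n \to \infty$ with each parity equally likely. After splitting off an invertible block, what remains is $2$ times a Haar-random alternating matrix of size $r_1$. Iterate.
\end{proof}

Write $r_j$ for $r_j(\Sel_{2^\infty} E^d)$.

\begin{proposition}
\label{P:Markov}
Fix $e \ge 1$ and $a_1,\ldots,a_{e+1} \ge 0$. Then
\[
 \Prob(r_j=a_j \text{ for } j \le e+1 \mid E)-\kappa(a_e,a_{e+1}) \Prob(r_j=a_j \text{ for } j \le e \mid E)
\]
tends to $0$ in probability.
\end{proposition}

\begin{proof}
Work on a grid of rank $r=a_1$. Since $E(k)[2]=0$, we have $\Sel_{2^j} E^d=(\Sel_{2^\infty} E^d)[2^j]$. So $r_j$ is the dimension of the image $V_j$ of $\Sel_{2^j} E^d$ in $\Sel_2 E^d=\F_2^r$. By Proposition~\ref{P:matrix}(a), the spaces $V_1,\ldots,V_e$ depend only on $M(\vec\fp) \bmod 2^e$.

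By Proposition~\ref{P:matrix}(b), the Cassels--Tate pairing of $x \in \Sel_{2^e} E^d$ with $y \in \Sel_2 E^d$ is
\begin{equation}
\label{E:form}
 2^{-e}\, \tilde x\, M(\vec\fp)\, y^t \bmod 2 .
\end{equation}
The reduction $x \mapsto \bar x \in V_e$ induces multiplication by $2^{e-1}$ on $\Sha$. Since the pairing on $\Sha$ is bilinear and alternating, for $y \in V_e$ the value \eqref{E:form} depends only on $\bar x$ and $y$, and defines an alternating form on $V_e$. Its kernel is $V_{e+1}$, by Theorem~\ref{T:MS}(a).

Thus $(r_1,\ldots,r_{e+1})$ is a function of the matrix $M(\vec\fp)$. This function makes sense for any matrix for which \eqref{E:form} defines an alternating form on $V_e$. Adding $2^eA$ to such a matrix leaves $V_1,\ldots,V_e$ unchanged, and adds the restriction of $A$ to the form. If $A$ is a uniformly random alternating matrix, the new form is a uniformly random alternating form on $V_e$. So the asserted relation holds exactly for $M(\vec\fp)+2^eA$. Apply Proposition~\ref{P:equidistribution}, and average over the grids belonging to $E$.
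\end{proof}

\subsection{Proofs of the main theorems}
\label{S:conclusion}

\begin{proof}[Proof of Theorem~\ref{T:twists}]
For each $E$, let $Y(E)$ be a permitted value of $Y$ at which the distance exceeds $\eta$, if there is one, and any permitted value otherwise. The curves with $H(E)<X^{1/2}$ are negligible. So it suffices to show that the distance from $\Qdist_{E,Y(E)}$ to $\Qdist$ tends to $0$ in probability, in the setting of Section~\ref{S:notation}.

By Propositions \ref{P:2-Selmer} and~\ref{P:Markov}, for each $e$ the conditional distribution of $(r_1,\ldots,r_e)$ given $E$ tends in probability to the one in Lemma~\ref{L:model}. Both for Selmer groups and in the model, the $r_j$ are nonincreasing and have constant parity, because the quotient by the maximal divisible subgroup has a nondegenerate alternating pairing. So if $r_e \le 1$, then $r_1,\ldots,r_e$ determine all the $r_j$, and hence the module. Every sequence in the support of $\Qdist$ has $r_e \le 1$ for some $e$. Thus $\Qdist_{E,Y(E)}({\mathscr S}) \to \Qdist({\mathscr S})$ in probability for each ${\mathscr S}$ in the support. Since $\Qdist$ is a discrete probability distribution, this gives convergence in total variation.
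\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The curves with $H_i(E) \le X$ are the twists $E_0^d$ with $E_0 \in \EE^0$, $H(E_0) \le X$, and $|d| \le Y_i(H(E_0))$, where
\[
 Y_1(t) \colonequals \exp(\phi(\log t))\,(X/t)^{1/6}, \qquad Y_2(t) \colonequals (X/t)^{5/6}, \qquad Y_3(t) \colonequals X^{1/c}.
\]
Distinct classes $d$ give distinct curves unless $j(E_0)=1728$, and in every case $E_0$ contributes $\asymp Y_i(H(E_0))$ curves. The heights $H_2$ and $H_3$ do not involve $\phi$, so for them we take $\phi(h)=h^{1/2}$.

Fix $\eta>0$. Let ${\mathscr B} \subseteq \EE^0$ consist of the curves that have $j=1728$ or violate the conclusion of Theorem~\ref{T:twists}. It contains $o(t^{5/6})$ curves of height at most $t$, while $\EE^0$ contains $\asymp t^{5/6}$, by Lemma~\ref{L:count}. By partial summation and the concavity of $\phi$, the total number of curves with $H_i(E) \le X$ has order of magnitude
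\[
 X^{5/6}\exp(\phi(\log X)), \qquad X^{5/6}\log X, \qquad X^{5/6+1/c}
\]
for $i=1,2,3$, respectively, and in each case the twists of curves in ${\mathscr B}$ are a proportion $o(1)$ of the total.

The inequality $Y_i(t) \ge \exp(\phi(\log t))$ holds for all $t \le X$ if $i=1$, and also if $i=3$ and $X$ is large. If $i=2$, it can fail only when $\log(X/t) \le \frac65 (\log X)^{1/2}$, and that range contributes $O(X^{5/6}(\log X)^{1/2})$ curves. Therefore all but a proportion $o(1)$ of the curves lie in twist classes in which the distribution of $\Seq'_E$ is within $\eta$ of $\Qdist$. Let $\eta \to 0$.
\end{proof}

\end{document}
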